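# Bridgeland stability and special Lagrangians in flat tori of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a principally polarised abelian variety of any dimension, with its flat metric. We prove that the Fukaya category of $X$ has a Bridgeland stability condition, with central charge the period of the holomorphic volume form, in which every special Lagrangian brane is semistable. More generally, the Harder–Narasimhan phases and mass of any brane are bounded by its Lagrangian angle and volume. Conversely, the homology class of every semistable object contains a special Lagrangian integral cycle.

## 1. Introduction

Thomas and Yau [TY] predicted that the existence of special Lagrangians is governed by stability. Joyce's formulation [Jo, Conjecture 3.2] has three parts.

- **(a)** The derived Fukaya category of a Calabi–Yau manifold has a Bridgeland stability condition with central charge $\int\Omega$.
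- **(b)** Special Lagrangian branes are semistable.
- **(c)** Semistable objects are represented by possibly singular special Lagrangians.

**Previous results.** The conjecture is understood in complex dimension one [PZ, HKK]. In higher dimensions there are results for particular classes of Lagrangians: circle-invariant ones [LO], sections in toric mirrors [St], noncompact products [Fa], and certain spheres in K3 surfaces, assuming a strong form of mirror symmetry [K3]. Y. Li [LiY] gave Floer-theoretic obstructions and proposed a variational approach using currents. Kapota and Solomon [KS] deduce (a)–(c) from split-generation and three conjectures about a singular geometric evolution. They establish those conjectures only for the two-torus.

On the mirror side, stability conditions are now known to exist in great generality [Liu, LMPSZ, Li, LLL, Ch]. Those constructions do not compare stability with the geometry of nonlinear Lagrangians. To my knowledge, (b) was not known for any compact Calabi–Yau manifold of complex dimension at least two. Nor was an existence theorem for all semistable classes known on any compact example of complex dimension at least three.

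### Setting

Let $X=\mathbb R^{2n}/\mathbb Z^{2n}$ with $\omega=\sum dx_j\wedge dy_j$. For $\tau$ in the Siegel upper half-space $\mathfrak h_n$, put
$$\Omega_\tau=\bigwedge_j\Big(dy_j-\sum_k\tau_{jk}\,dx_k\Big).$$
This gives all principally polarised abelian varieties. Scale the flat Kähler metric so that $|\Omega_\tau|$ is the volume element on Lagrangian planes. Phases are measured in radians, so the shift $[1]$ adds $\pi$.

A *special Lagrangian cycle of phase $\theta$* is a closed integral $n$-current calibrated by $\operatorname{Re}(e^{-i\theta}\Omega_\tau)$. By Almgren's theorem it is smooth outside a closed set of dimension at most $n-2$.

A *brane* is a closed graded spin Lagrangian $L$ that bounds no nonconstant holomorphic disc for some compatible almost complex structure. Its grading is $\theta_L=\arg\Omega_\tau|_L$. Let $\mathcal F_n$ be the split-closed derived Fukaya category of such branes, and let $E$ be the Tate curve over the complex Novikov field $\Lambda$. We identify $NS(E^n)$ with the integral symmetric matrices. We use homological mirror symmetry for tori in the following form.

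- **(M1)** There is an equivalence $\mathcal F_n\simeq D^b(E^n)$ taking products of branes to external tensor products. (See [AS, Corollary 1.4], whose equivalence is built from product tori, and the Künneth theorem [Am, Fu2].)
- **(M2)** For rational symmetric $B$, the affine torus $\{y=Bx+c\}$ corresponds to a simple semihomogeneous bundle of slope $B$. Its rank is the degree of the torus over the $x$-torus [PZ, Fu1].

For $F\in D^b(E^n)$ set
$$Z_\tau(F)=\int_{E^n}e^{-\tau}\operatorname{ch}F .$$
This is a linear combination of minors of $\tau$. The forms $\Omega_B$ span the constant primitive $n$-forms, and their coefficients span the minors. So there is a unique primitive class $[F]\in H_n(X;\mathbb R)$ with $\int_{[F]}\Omega_\tau=Z_\tau(F)$ for all $\tau$. For a brane this is its homology class (see §4).

### Results

**Theorem A.** For every $n$ and $\tau$ there is a stability condition $\sigma_\tau$ on $\mathcal F_n$ with central charge $\int\Omega_\tau$. It has the support property and depends continuously on $\tau$. If a brane $L$ has Harder–Narasimhan (HN) factors $F_j$ of phases $\theta_j$, then
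$$\sum_j|Z_\tau(F_j)|\,e^{t\theta_j}\ \le\ \int_L e^{t\theta_L}\,d\mathrm{vol}\qquad\text{for all }t\in\mathbb R. \tag{1}$$
In particular $\min\theta_L\le\theta_j\le\max\theta_L$, and every special Lagrangian brane is semistable.

**Theorem B.** If $F$ is $\sigma_\tau$-semistable of phase $\theta$, then $[F]$ is represented by a special Lagrangian cycle of phase $\theta$.

Applying Theorem B to the HN factors in Theorem A gives a statement that mentions no category.

**Corollary C.** For every brane $L$ there are special Lagrangian cycles $S_1,\dots,S_r$, with strictly decreasing phases in $[\min\theta_L,\max\theta_L]$, such that
$$[L]=\sum_j[S_j],\qquad \sum_j\operatorname{Vol}(S_j)\le \operatorname{Vol}(L).$$

Theorem A proves (a) and (b) for these manifolds. It also puts all positive branes in one abelian category, the heart with phases in $(-\pi/2,\pi/2]$. The existence of $\sigma_\tau$ is a short consequence of recent work. The new results are (1), Theorem B, and the product theorem 3.1. The proof of (1) applies unchanged to immersed branes with bounding cochains, in any framework where (M1) and (M2) hold for them. Theorem B uses no Floer theory.

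Theorem B proves (c) at the level of homology classes only. We do not make the singular cycle into an object isomorphic to $F$, and we prove nothing about mean curvature flow.

## 2. The stability conditions and their masses

The field $\Lambda$ is abstractly isomorphic to $\mathbb C$. Write $v(F)$ for the polynomial $\tau\mapsto Z_\tau(F)$, and $I$ for the identity matrix. All stability conditions on $E^n$ below have the support property for some numerical lattice. That property passes to any quotient lattice through which the central charge factors. We use three known facts.

- **(Q1)** There is a stability condition with central charge $Z_{iI}$. It has the support property for the restriction of $v$ to diagonal matrices [Liu; LMPSZ, Theorem 4.5].
- **(Q2)** For any stability condition on $E^n$, the skyscraper sheaves are stable of a common phase [FLZ]. This phase and the central charge determine the stability condition [LMPSZ, Theorem 1.1].
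- **(Q3)** Any stability condition on $E^n$ is invariant under translations and $\operatorname{Pic}^0$. It can be transported in either direction along an isogeny $f$, so that $f_*$ and $f^*$ preserve semistability and phases [Po, §2.2 and Theorem 3.5.1; Li, §5].

**Proposition 2.1.** There is a unique family $(\sigma_\tau)_{\tau\in\mathfrak h_n}$ with central charges $Z_\tau$, skyscrapers of phase $0$, and the support property for $v$. It is continuous.

*Proof.* Isogenies and line bundle twists realise the group of maps
$$g(\tau)=A^T\tau A+B,\qquad A\in GL_n(\mathbb Q),\ B\in \operatorname{Sym}_n(\mathbb Q).$$
So (Q1)–(Q3) define $\sigma_\tau$ on the dense orbit of $iI$.

By (Q2), the rational orthogonal group preserves $\sigma_{iI}$. Its conjugates of diagonal matrices are dense among the real symmetric matrices. Thus (Q1) gives
$$\sup_{\|B\|\le1}|Z_B(F)|\le C|Z_{iI}(F)|$$
for semistable $F$. This is the support property for $v$.

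Transporting by $g$ gives the same inequality at $g(iI)$, with $g(B)$ in place of $B$ and the same constant. Bridgeland's deformation theorem [Br] therefore gives a continuous family over $g(U)$, where $U$ is a neighbourhood of $iI$ independent of $g$. These sets cover $\mathfrak h_n$. The families agree on overlaps by (Q2). ∎

For an object with HN factors $F_j$ of phases $\theta_j$, put
$$m^t(F)=\sum_j|Z(F_j)|e^{t\theta_j},\qquad m=m^0 .$$
This *deformed mass* is continuous in the stability condition, additive on direct sums, and subadditive in exact triangles [Ik; HLR]. By (Q2) and (Q3),
$$m^t_{f^*\tau}(f^*F)=\deg f\cdot m^t_\tau(F),\qquad m^t_\tau(f_*F)=m^t_{f^*\tau}(F),\qquad m^t_{\tau+B}(F\otimes\mathcal O(B))=m^t_\tau(F). \tag{2}$$

**Lemma 2.2.** The function $\tau\mapsto m^t_\tau(F)$ is convex along segments whose direction has rank one. Its logarithm is plurisubharmonic.

*Proof.* Let $F_j$ be the HN factors at $\tau_0$. For $\tau$ near $\tau_0$, the phases of the different $F_j$ lie in disjoint short intervals. So $m^t_\tau(F)=\sum m^t_\tau(F_j)$. The function $|z|e^{t\arg z}$ is convex and homogeneous on a narrow sector. Hence
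$$m^t_\tau(F)\ge\sum_j|Z_\tau(F_j)|e^{t\arg Z_\tau(F_j)}\quad\text{near }\tau_0,\text{ with equality at }\tau_0. \tag{3}$$
Minors are affine in rank-one directions, so the right side is convex in those directions. It is a sum of exponentials of pluriharmonic functions, so its logarithm is plurisubharmonic. Both properties pass to a continuous function that has such a local minorant at every point. ∎

**Lemma 2.3.**

1. For fixed $F$, the HN phases are bounded uniformly in $\tau$. Moreover $m^t_\tau(F)\le C\sum_k|\det(B_k-\tau)|$ for finitely many matrices $B_k$.
2. For fixed $\tau$, $t$ and a split generator $\mathcal G$, there is $C$ such that, for all $F$,
$$m^t_\tau(F)\le C\sum_je^{-\pi tj}\dim\operatorname{Hom}^j(\mathcal G,F).$$

*Proof.* Line bundles are images of skyscrapers under autoequivalences, so they are stable by (Q2). The nonzero maps $\mathcal O(B)\to\mathcal O_p\to\mathcal O(B)[n]$ put their phases in $[-n\pi,0]$. Every object is a summand of an iterated extension of shifted line bundles. This proves the first claim.

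The structure sheaf of the diagonal is a summand of an iterated extension of shifts of $\mathcal G^\vee\boxtimes\mathcal G$. Applying the associated functors to $F$ proves the second claim. ∎

## 3. Products of semistable objects

**Theorem 3.1.** If $F\in D^b(E^a)$ and $G\in D^b(E^b)$ are $\sigma_{iI}$-semistable, then $F\boxtimes G$ is $\sigma_{iI}$-semistable, and the phases add. Consequently $m^t_{iI}(F\boxtimes G)=m^t_{iI}(F)\,m^t_{iI}(G)$ for all $F$ and $G$.

We vary one elliptic factor at a time. Write $E^n=E^{n-1}\times E$, and let $\sigma_z$ denote $\sigma_{\operatorname{diag}(i,\dots,i,z)}$ for $z\in\mathfrak h=\mathfrak h_1$. A prime on $\sigma$, $Z$ or $m$ refers to $\sigma_{iI}$ on $E^{n-1}$. For $p\in E$, let $\iota_p$ be the inclusion of the fibre and put $F_p=\iota_p^*F$. Then
$$Z_z(F)=u-zw,\qquad u,w\in\mathbb Z[i],\quad w=Z'(F_p).$$
For semistable $F$ define
$$z_F=u/w\in\mathbb P^1(\mathbb C),\qquad \Delta(F)=-\operatorname{Im}(u\bar w)\in\mathbb Z .$$

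An autoequivalence $\Phi$ of the last factor acts on $(u,w)$ through $SL_2(\mathbb Z)$ and preserves $\Delta$. Let $g(z)=(az+b)/(cz+d)$ be the corresponding Möbius map. By (Q2), $\Phi$ carries $\sigma_z$ to $\sigma_{gz}$ up to rescaling and rotation. Thus
$$m^t_{gz}(\Phi F)=e^{t\delta}\,|cz+d|^{-1}\,m^t_z(F). \tag{4}$$
The rotation $\delta$ is a continuous branch of $-\arg(cz+d)$ and does not depend on $n$. To see this, check generators. For a twist, $\delta=0$. For the Fourier–Mukai transform, $\delta$ is the phase of $\mathcal O_{\rm pt}\boxtimes\mathcal O_E$. This lies in $[-\pi,0]$ because of the maps to and from a skyscraper.

**Lemma 3.2.** The functor $\iota_{p*}$ preserves semistability and phases. If $F$ is $\sigma_z$-semistable of phase $\theta$, then $F_p$ has phases in $[\theta,\theta+\pi]$.

*Proof.* We follow [Li, Lemma 2.3]. Each HN factor $H$ of $\iota_{p*}F_p$ is $\operatorname{Pic}^0(E)$-invariant. It is therefore supported on finitely many fibres, so $H(-p)\cong H$.

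Consider the triangle $F(-p)\to F\to\iota_{p*}F_p$. It shows that the first HN factor has a nonzero map to $F$ or $F[1]$, and that the last receives a nonzero map from $F$ or $F[1]$. So $\iota_{p*}F_p$ has phases in $[\theta,\theta+\pi]$.

By [Po, Corollary 2.2.2], this implies that $\sigma_z$ induces a stability condition on the fibre through $\iota_{p*}$. It equals $\sigma'$ by (Q2). ∎

The next inequality is a form of Liu's quadratic inequality [Liu]. Write $d$ for hyperbolic distance.

**Lemma 3.3.** If $F$ is $\sigma_z$-semistable, then $z_F\notin\mathfrak h$. Equivalently, $\Delta(F)\ge0$.

*Proof.* Suppose $z_F\in\mathfrak h$. Consider pairs $(\zeta,H)$ such that $H$ is $\sigma_\zeta$-semistable, $z_H\in\mathfrak h$, and
$$d(z,\zeta)+d(\zeta,z_H)\le d(z,z_F).$$
Choose a pair minimising $|Z_\zeta(H)|/\sqrt{\operatorname{Im}\zeta}$. The minimum exists: $\zeta$ stays in a compact set, the support property leaves finitely many relevant classes, and the existence of a semistable object in a given class is a closed condition.

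For fixed $H$ the minimised quantity is a constant times $\sinh(d(\zeta,z_H)/2)$. If $H$ were stable, moving $\zeta$ slightly towards $z_H$ would decrease it.

So $H$ has at least two Jordan–Hölder factors $H_k$. The number $1/(z_H-\zeta)=w/Z_\zeta(H)$ is a convex combination of the numbers $1/(z_{H_k}-\zeta)$. Let $K$ be the closed hyperbolic disc about $\zeta$ of radius $d(\zeta,z_H)$. The map $\xi\mapsto1/(\xi-\zeta)$ sends $\mathbb P^1\setminus K$ to a Euclidean disc, which is convex. Hence some $z_{H_k}$ lies in $K$. The pair $(\zeta,H_k)$ contradicts minimality. ∎

If $z_F\notin\mathfrak h$, then $\log(|u-zw|/\sqrt{\operatorname{Im}z})$ has hyperbolic gradient at most $1/2$. By (3) and Lemma 3.3, for every nonzero $F$ the function $\log(m_z(F)/\sqrt{\operatorname{Im}z})$ has lower Dini derivative at least $-1/2$ along each geodesic. Integrating gives
$$\frac{m_\zeta(F)}{\sqrt{\operatorname{Im}\zeta}}\le e^{d(z,\zeta)/2}\,\frac{m_z(F)}{\sqrt{\operatorname{Im}z}}. \tag{5}$$

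**Lemma 3.4.** Fix $F$, $x$, $t$ and $\epsilon>0$. For every sufficiently large $s$, and all $p$ outside a finite set depending on $s$,
$$\big|\,s^{-1}m^t_{x+is}(F)-e^{-\pi t/2}\,m'^{\,t}(F_p)\big|<\epsilon .$$

*Proof.* Put $z=x+is$. Let $D\subset E$ consist of $k$ distinct points. For any object $H$, the triangle $H(-D)\to H\to H|_D$, Lemma 3.2 and (5) give
$$\sum_{p\in D}m'(H_p)\le m_z(H)+m_{z+k}(H)\le(2+k/s)\,m_z(H).$$
The values of $m'$ are sums of moduli of Gaussian integers, so they form a discrete set. Letting $k\to\infty$ gives
$$m'(H_p)\le m_z(H)/s\quad\text{for all but finitely many }p. \tag{6}$$

The function $\mu(s)=m_{x+is}(F)$ is convex, and $\mu(s)/s$ is nonincreasing by (5). So $\mu(s)/s$ and all subderivatives of $\mu$ tend to a common finite limit $R$.

Let $F_j$ be the HN factors at $z$, with phases $\theta_j$. Choose $p$ so that (6) holds for each $F_j$. Let the HN factors of $(F_j)_p$ have masses $r_{jk}$ and phases $\theta_j+\pi/2+\beta_{jk}$. Then $r_{jk}\ge1$, and $|\beta_{jk}|\le\pi/2$ by Lemma 3.2. Differentiating the minorant (3) shows that $\sum r_{jk}\cos\beta_{jk}$ is a subderivative of $\mu$ at $s$. By (6),
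$$\sum r_{jk}\cos\beta_{jk}\ \le\ \sum r_{jk}\ \le\ \mu(s)/s .$$
Both ends tend to $R$. It follows that
$$\max|\beta_{jk}|\to0,\qquad \sum_j\Big|\,m_z(F_j)/s-\sum_kr_{jk}\Big|\to0 .$$

The phases $\theta_j+\pi/2+\beta_{jk}$ are arguments of Gaussian integers of bounded modulus, so they lie in a fixed discrete set. For large $s$ they are therefore weakly decreasing in $j$. After equal phases are grouped, these factors form the HN filtration of $F_p$. The $\theta_j$ are bounded by Lemma 2.3, and the claim follows. ∎

*Proof of Theorem 3.1.* We first prove $m^t(F\boxtimes G)\le m^t(F)m^t(G)$ for all $F$ and $G$, by induction on $a$. The case $a=0$ is trivial. Fix $G$, vary the parameter $z$ of the last factor of $E^a$, and put
$$D_z(F)=m^t_z(F\boxtimes G)-m^t_z(F)\,m^t(G).$$
We show that $D_z(F)\le0$ for all $z$. By subadditivity it is enough to treat $\sigma_z$-stable $F$. For these we use a second induction, on $\Delta(F)$, in the style of [BMS].

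First consider the two ends of a vertical line $x+is$ with $x\in\mathbb Q$. Apply Lemma 3.4 to $F$ and to $F\boxtimes G$. With the induction on $a$, this gives the first inequality in
$$\limsup_{s\to\infty}D_{x+is}(F)/s\le0,\qquad \limsup_{s\to0}D_{x+is}(F)\le0. \tag{7}$$
The second follows from the first by (4). Indeed, if $g(x)=\infty$, then $g$ maps this line to a vertical line, with $|cz+d|=|c|s$ and $\operatorname{Im}gz=1/(c^2s)$.

Stability is open and $D_z$ is continuous, so we may move $z$ slightly. We arrange that $z$ lies on a geodesic with rational endpoints that passes through $\bar z_F$ if $\Delta(F)>0$, and ends at $z_F$ if $\Delta(F)=0$. This is possible because $z_F\in\mathbb P^1(\mathbb Q(i))$. Using (4), move an endpoint to $\infty$, choosing $z_F$ in the second case. The geodesic becomes a line $x+is$ with $x\in\mathbb Q$. On this line $Z(F)$ has constant argument, and its modulus is affine in $s$.

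Let $J$ be the maximal open interval of this line that contains $z$ and on which $F$ is stable. By Lemma 2.2, $D(F)$ is convex on $J$.

Suppose $J$ has an endpoint $\zeta\in\mathfrak h$. There $F$ is strictly semistable, of phase $\theta$ say, with stable factors $F_k$. Their vectors $(u,w)$ are not all proportional, since $F$ is stable at nearby points. Write $Z_\zeta=re^{i\theta}$ and $w=e^{i\theta}(\alpha+i\beta)$ with $r,\alpha,\beta$ real. Then
$$\Delta=r\beta-(\operatorname{Im}\zeta)(\alpha^2+\beta^2).$$
This form has signature $(1,2)$, and the $F_k$ lie in its closed forward cone by Lemma 3.3. Hence $\Delta(F)>\sum\Delta(F_k)$. By induction,
$$D_\zeta(F)\le\sum_kD_\zeta(F_k)\le0.$$
Any other end of $J$ is covered by (7). Convexity now gives $D(F)\le0$ on $J$, which completes both inductions.

If $F$ and $G$ are semistable, letting $t\to\pm\infty$ in the inequality shows that $F\boxtimes G$ is semistable of the sum of the phases. In general, $F\boxtimes G$ is filtered by the products of HN factors, and this filtration can be ordered by decreasing total phase. This gives multiplicativity. ∎

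By (2), it follows that
$$m^t_{\tau\oplus\dots\oplus\tau}(F^{\boxtimes k})=m^t_\tau(F)^k \tag{8}$$
on the dense orbit of $iI$. By continuity, (8) holds for all $\tau$.

## 4. Proof of Theorem A

We bound the mass at the real boundary of $\mathfrak h_n$ by intersection numbers with flat tori. Plurisubharmonicity carries this bound to the interior, with a loss that is subexponential in $n$. Tensor powers then remove the loss.

For rational symmetric $B$, put
$$h^j(F,B)=\min_V\ \dim\operatorname{Hom}^j(V,F)/\operatorname{rk}V,$$
where $V$ ranges over the simple semihomogeneous bundles of slope $B$. These bundles form one $\operatorname{Pic}^0$-orbit, and every semihomogeneous bundle of slope $B$ is filtered by them [Muk]. In this section $\epsilon\to0$ through the values $1/(l!)^2$.

**Lemma 4.1.** $\ \limsup_{\epsilon\to0}m^t_{B+i\epsilon I}(F)\le\sum_je^{-\pi tj}h^j(F,B)$.

*Proof.* First let $B=0$. The $j$-th cohomology sheaf of the Fourier–Mukai transform $\hat F$ has rank $r_j=h^j(F,0)$. A sheaf of rank $r$ is an iterated extension of $\mathcal O^r$ and shifts of torsion sheaves. So $F$ is an iterated extension of the objects $\mathcal O_0^{r_j}[-j]$ and of objects $G$ with $\hat G$ torsion. The skyscrapers contribute $\sum r_je^{-\pi tj}$.

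Choose a split generator $\mathcal G$ whose transform is a sum of powers of a symmetric ample line bundle. For $\epsilon=N^{-2}$, (2) and Lemma 2.3 give
$$m^t_{i\epsilon I}(G)=N^{-2n}m^t_{iI}([N]^*G)\le CN^{-2n}\dim\operatorname{Hom}^*([N]^*\hat{\mathcal G},\hat G).$$
This is $O(N^{-2})$, because the support of $\hat G$ has dimension at most $n-1$.

For general $B$, choose $N_0$ with $N_0^2B$ integral. Apply the case just proved to $F_1=[N_0]^*F\otimes\mathcal O(-N_0^2B)$. The bundle $[N_0]_*\mathcal O(N_0^2B)$ is semihomogeneous of slope $B$ and rank $N_0^{2n}$. Adjunction and a general twist give $h^j(F_1,0)\le N_0^{2n}h^j(F,B)$. Now use (2). ∎

Let $L$ be a brane with mirror $F$. Continue its grading over $\mathfrak h_n$, writing it as $\theta_\tau$, and put
$$\mathcal I(\tau)=\int_Le^{t\theta_\tau}|\Omega_\tau|.$$
Fix $\tau_0=B_0+iA^TA$. For complex symmetric $W$ with $\|W\|\le1$ and $I-W$ invertible, put
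$$\tau(W)=B_0+iA^T(I-W)^{-1}(I+W)A .$$
This maps the open ball onto $\mathfrak h_n$ and unitary $W$ to real matrices.

In the coordinates $Ax$ and $A^{-T}(y-B_0x)$, a Lagrangian plane is spanned by the columns of $\binom PQ$ with $P+iQ$ unitary. The matrix $U=(Q+iP)(Q-iP)^{-1}$ is symmetric and unitary. Direct substitution shows that on this plane
$$\Omega_{\tau(W)}=\frac{\det(I-WU)}{\det(I-W)}\;\Omega_{\tau_0}. \tag{9}$$
In particular $\theta_\tau$ is uniformly bounded, and $\mathcal I$ extends continuously to real $\tau$.

**Step 1: the boundary estimate.** Let $B$ be rational. The tori $T_c=\{y=Bx+c\}$, for $c\in\mathbb R^n/\mathbb Z^n$, have some degree $r$ over the $x$-torus. They are graded by $\arg\det(B-\tau)\in(-n\pi,0)$.

A transverse intersection point of $T_c$ and $L$ has degree $j$ exactly when $\theta_\tau\to-\pi j$ there as $\tau\to B$. For a tangent plane $y=B'x$, graded in the same way, both descriptions count the negative eigenvalues of $B'-B$. The general case follows by perturbation and shift. Let $L^j\subset L$ be the set of points where $\Omega_B\neq0$ and this limit is $-\pi j$.

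For almost every $c$, the torus $T_c$ is transverse to $L$. The Floer complex then has one generator for each intersection point. By (M2) and the area formula,
$$h^j(F,B)\le\frac1r\int\#(T_c\cap L^j)\,dc=\int_{L^j}|\Omega_B| .$$
The same count with signs gives $Z_B(F)=\int_L\Omega_B$. Thus $[F]=[L]$, and the central charge is the period.

By Lemma 4.1,
$$\limsup_{\epsilon\to0}m^t_{B+i\epsilon I}(F)\le \mathcal I(B) \tag{10}$$
for rational $B$. Choose a basis of the real symmetric matrices consisting of rank-one matrices. In this basis the functions $B\mapsto m^t_{B+i\epsilon I}(F)$ are separately convex and locally uniformly bounded, by Lemmas 2.2 and 2.3. They are therefore locally uniformly Lipschitz. So (10) holds for all real $B$.

**Step 2: averaging.** Put
$$\kappa(W)=|\det(I-W)|\,e^{t\arg\det(I-W)},$$
with the argument continued from $W=0$. The function $\kappa(W)\,m^t_{\tau(W)+i\epsilon I}(F)$ is plurisubharmonic by Lemma 2.2. It is bounded uniformly in $\epsilon$ by Lemma 2.3.

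Let $\mathbb E$ be the average over symmetric unitary matrices for the probability measure invariant under $W\mapsto u^TWu$, $u\in U(n)$. This is the circular orthogonal ensemble. Apply the sub-mean inequality on each disc $\{\zeta W:|\zeta|\le1\}$ and average:
$$m^t_{\tau_0+i\epsilon I}(F)\le\mathbb E\big[\kappa(W)\,m^t_{\tau(W)+i\epsilon I}(F)\big].$$
Let $\epsilon\to0$, using (10), Fatou's lemma and (9):
$$m^t_{\tau_0}(F)\le\int_L\mathbb E[\kappa(WU)]\;e^{t\theta_{\tau_0}}|\Omega_{\tau_0}| .$$
Write $U=uu^T$ with $u$ unitary. Then $WU$ is conjugate to $u^TWu$, so the expectation does not depend on $U$. The Selberg–Morris integral evaluates it ([Fo, Chapter 4]; compare [KeS]):
$$K_n(t):=\mathbb E[\kappa(W)]=\prod_{j=0}^{n-1}\frac{\Gamma(1+j/2)\,\Gamma(2+j/2)}{|\Gamma((3+j+it)/2)|^2}.$$
The factors tend to $1$ as $j\to\infty$, so $K_n(t)^{1/n}\to1$. We have proved
$$m^t_{\tau_0}(F)\le K_n(t)\,\mathcal I(\tau_0).$$

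**Step 3: tensor powers.** Apply this to the brane $L^k\subset X^k$. By (M1) and (8),
$$m^t_{\tau_0}(F)^k\le K_{nk}(t)\,\mathcal I(\tau_0)^k .$$
Taking $k$-th roots and letting $k\to\infty$ gives (1). Letting $t\to\pm\infty$ gives the phase bounds. ∎

## 5. Proof of Theorem B

We degenerate $E^n$ to a fine union of toric varieties and take the semistable reduction of $F$. Its equivariant K-theory class defines a polyhedral Lagrangian cycle. As the mesh tends to zero, semistability forces each piece of this cycle to have the same phase.

The cycle construction is a K-theoretic form of the coherent–constructible correspondence [FLTZ]. Treating models over a valuation ring as metrics is an idea from the categorical Kähler geometry of Haiden, Katzarkov, Kontsevich and Pandit.

### 5.1 Reductions

It suffices to find closed integral Lagrangian currents in the class $[F]$ with volume arbitrarily close to $|Z_\tau(F)|$. By Federer–Fleming compactness they have a limit of volume at most $|Z_\tau(F)|$, and this limit is calibrated.

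Passing to Jordan–Hölder factors, we may assume that $F$ is stable. Stability is open and the metrics vary continuously, so we may take $\tau$ in a dense set. Let $H$ be the matrix of the form $\sum x_j^2+\sum_{j<k}(x_j-x_k)^2$. We assume
$$M_0^T\tau M_0=B+iaH,$$
with $M_0$ integral of positive determinant, $B$ rational, and $a>0$.

There is a field isomorphism from $\Lambda$ to the Puiseux field $\overline{\mathbb C((q))}$ matching the $j$-invariants of the Tate curves. Indeed, both fields are algebraically closed of cardinality continuum, and both invariants are transcendental. So we may assume that $F$ is defined over $\mathbb C((q^{1/d}))$ for some $d$.

### 5.2 The degeneration

Let $R=\mathbb C[[\varpi]]$ and $T=\mathbb G_m^n$. The hyperplanes $x_j\in\mathbb Z$ and $x_j-x_k\in\mathbb Z$ give a unimodular triangulation of $\mathbb R^n$. Mumford's construction [Mum] gives a regular projective model $\mathcal Y/R$ of $Y=T/\varpi^{\mathbb Z^n}$. A finite-index sublattice $P\subset\mathbb Z^n$ gives an étale cover $p:\mathcal Y_P\to\mathcal Y$.

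If $P\subset3\mathbb Z^n$, the special fibre of $\mathcal Y_P$ has simple normal crossings. Its closed strata are smooth projective toric varieties $V_\rho$ of dimension $n-\dim\rho$, indexed by the simplices $\rho$ of $\mathbb R^n/P$.

An integral symmetric matrix $Q$ defines a line bundle $L_Q$ on $\mathcal Y$, of class $Q$ on $Y$. On the universal cover its divisor is $\sum_v\psi(v)V_v$, where
$$\psi(v)=\tfrac12\Big(v^TQv-\sum_jQ_{jj}v_j\Big).$$
The bundle $L_H$ is ample.

Consider families $a=(a_\rho)$ with $a_\rho\in K_0(V_\rho)\otimes\mathbb R$, indexed by simplices modulo $\mathbb Z^n$. Call $a$ *compatible* if $a_\rho|_{V_{\rho'}}=a_{\rho'}$ whenever $\rho\subset\rho'$. Write $Q|\rho$ for the Gram matrix of $Q$ in a lattice basis of the tangent space of $\rho$.

**Lemma 5.1.** For compatible $a$,
$$\sum_\rho(-1)^{\dim\rho}\chi(V_\rho,a_\rho\otimes L_Q^{-1})=\sum_\rho\frac{\det(-Q|\rho)}{(\dim\rho)!}\int_{V_\rho}\operatorname{ch}a_\rho. \tag{11}$$

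*Proof.* Work modulo $3\mathbb Z^n$, which multiplies both sides by $3^n$. Let $D_v$ be the divisor class of $V_v$. A compatible class times a nonconstant monomial in the $D_v$ can be integrated: remove one factor $D_v$ and integrate over $V_v$. Compatibility makes the result independent of the factor chosen.

Put $\mathrm{Td}=\prod_vD_v/(1-e^{-D_v})$. Toric Riemann–Roch gives
$$\chi(V_\rho,a_\rho)=\int\operatorname{ch}a\cdot\mathrm{Td}\cdot\prod_{v\in\rho}(1-e^{-D_v}).$$
The alternating sum of the last products is $1-e^{-\sum D_v}$, and $\sum D_v$ vanishes on every component. Hence the left side of (11) equals
$$\sum_v\int_{V_v}\operatorname{ch}a\cdot e^{-c_1(L_Q)}.$$
It therefore suffices to show that
$$\sum_{\dim\rho=l}\det(Q|\rho)\int_{V_\rho}\operatorname{ch}_{n-k}(a)\,c_1(L_Q)^{k-l} \tag{12}$$
is independent of $l\in\{0,\dots,k\}$. This expression is polynomial in $Q$, so we may take $Q$ positive definite and use it as a Euclidean metric.

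Let $\rho$ have circumcentre $o$ and circumradius $r$. Changing $\psi$ by an affine function does not change $c_1(L_Q)|_{V_\rho}$. So
$$c_1(L_Q)|_{V_\rho}=\sum_{\rho'=\rho\cup\{u\}}\tfrac12(|u-o|^2-r^2)\,[V_{\rho'}].$$
By Pythagoras, the coefficient equals $h^2\beta_u$. Here $h$ is the height of $u$ over $\rho$, and $\beta_u$ is the barycentric coordinate at $u$ of the circumcentre of $\rho'$. Now $\det(Q|\rho')=h^2\det(Q|\rho)$ and $\sum_{u\in\rho'}\beta_u=1$. Thus (12) has the same value at $l$ and $l+1$. ∎

### 5.3 Semistable reduction

Embed $\mathcal Y$ in a projective space $\mathbb P_R$ by a power of $L_H$, with hyperplane class $h$. We use [LLL, Theorems 1.1, 1.3 and 10.3]. For $s\gg0$ there is a stability condition on $\mathcal Y$ over $R$ whose central charge on each fibre is, up to a constant, $\int_{\mathbb P}e^{-ish}\operatorname{ch}$ of the pushforward. On the special fibre it has a *mass–Hom bound*: for each perfect $A$ there is $C_A$ with $\dim\operatorname{Hom}(A,\cdot)\le C_A\,m(\cdot)$.

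Take a large integer $c$ with $cB$ integral. Choose $s$ so that $sh=caH$, and twist by $L_{cB}$. After normalising, we get a relative stability condition $\sigma^c$ with central charge
$$Z^c=\sum_k\gamma_k\,\chi(\,\cdot\otimes L_{Q_k}^{-1})$$
for finitely many $\gamma_k\in\mathbb C$ and integral $Q_k$. By Grothendieck–Riemann–Roch, on $Y$ we have
$$Z^c=\int_Ye^{-c(B+iaH)}\operatorname{td}(\mathbb P)^{-1}\operatorname{ch}.$$

For sufficiently divisible $N$, put
$$q=\varpi^{cN^2},\qquad M=cNM_0,\qquad P=NM_0^{-1}\mathbb Z^n\subset3\mathbb Z^n .$$
The matrix $M$ defines an isogeny $f:T/\varpi^P\to T/q^{\mathbb Z^n}=E^n$. Its kernel is a finite group $G\subset T(\mathbb C)$ with character group $\mathbb Z^n/M^T\mathbb Z^n$.

A class $Q'$ on $E^n$ and the class $Q=cM_0^TQ'M_0$ on $Y$ have the same pullback to $T/\varpi^P$. Hence
$$\chi(p_*f^*F\otimes L_Q^{-1})=\det M\cdot Z_{Q'}(F). \tag{13}$$
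Put $\tilde Z=\sum\gamma_kZ_{Q'_k}$ and $\tilde\Omega=\sum\gamma_k\Omega_{Q'_k}$. These do not depend on $N$. The class $c(B+iaH)$ corresponds to $\tau$, and $h$ corresponds to a class of size $O(1/c)$. So $\tilde Z\to Z_\tau$ and $\tilde\Omega\to\Omega_\tau$ as $c\to\infty$.

For large $c$, deform $\sigma_\tau$ to central charge $\tilde Z$. Then $F$ remains stable, of some phase $\tilde\theta$. By (Q2) and (Q3), transport along $f$ and $p$ takes this deformation to the geometric generic fibre of $\sigma^c$, up to a positive scalar. So $p_*f^*F$ is $\sigma^c$-semistable of phase $\tilde\theta$.

Now fix $c$. All constants below may depend on $c$ and $F$, but not on $N$. Let $\iota$ denote the inclusion of the special fibre.

**Lemma 5.2.** The object $f^*F$ extends to a $G$-equivariant complex $\mathcal E$ on $\mathcal Y_P$ such that, with $F_0=\iota^*\mathcal E$, the object $p_*F_0$ is semistable of phase $\tilde\theta$.

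*Proof.* We use the following facts from [BLM, Parts III and IV]. Semistability is open in families. There is a slicing $\mathcal P_R$ of $D^b(\mathcal Y)$ for which $\iota_*$ and restriction to the generic fibre preserve semistability and phases. For an object of $\mathcal P_R(\theta)$, the kernels of $\varpi^k$ stabilise. Let $\mathcal P_0$ be the slicing on the special fibre.

First, $\mathcal P_0$ is invariant under the connected group $T\times\operatorname{Hom}(\mathbb Z^n,\mathbb G_m)$, where the second factor acts by flat line bundles. To see this, let $A$ be semistable and let $g_0A$ have HN factors $A_j$. For general $g$, openness shows that the $gA_j$ are the HN factors of $gg_0A$. It also shows that $gg_0A$ is semistable of the same phase as $A$. So there is only one factor, and it has that phase.

Second, $\mathcal A\in\mathcal P_R(\ge\theta)$ if and only if $\iota^*\mathcal A\in\mathcal P_0(\ge\theta)$. The forward direction is adjunction. Conversely, suppose the last HN factor of $\mathcal A$ has phase below $\theta$. Multiplication by $\varpi$ is not surjective on this factor: otherwise stabilisation of kernels would make it invertible, contrary to Nakayama's lemma. The nonzero map from $\mathcal A$ to the cokernel factors through $\operatorname{Cone}(\varpi)=\iota_*\iota^*\mathcal A$. So $\iota^*\mathcal A\notin\mathcal P_0(\ge\theta)$.

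It follows that $\mathcal P_R$ is invariant under the finite group $G\times\operatorname{Hom}(\mathbb Z^n/P,\mathbb C^*)$. It therefore lifts to the equivariant category [Po, §2.2], which is $D^b_G(\mathcal Y_P)$.

Take any equivariant extension of $f^*F$. Replace it by its HN factor of phase $\tilde\theta$, and then by the image of $\varpi^k$ for large $k$. Neither step changes the generic fibre. On the resulting object $\varpi$ is injective, so its cone lies in $\mathcal P_R(\tilde\theta)$. ∎

The complex $F_0$ is perfect, since $\mathcal Y_P$ is regular. By (13), $p_*F_0$ has mass $O(N^n)$.

### 5.4 Local building blocks

Each $V_\rho$ is a product of permutohedral varieties. These are iterated blow-ups of projective spaces along invariant centres of the same kind. The theorems of Beilinson and Orlov therefore give $V_\rho$ a full exceptional collection $(A_{\rho,j})$ of $T$-equivariant objects. Choose these collections invariantly under $\mathbb Z^n$-translation.

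A $G$-equivariant complex $K$ on $V_\rho$ has a filtration with factors $A_{\rho,j}\otimes\operatorname{RHom}(A_{\rho,j}^\sharp,K)$, where $A^\sharp$ is the dual collection. The same holds for $T$. In particular,
$$K_0^G(V_\rho)=K_0^T(V_\rho)\otimes_{R(T)}R(G). \tag{14}$$

Resolve the structure sheaf of the special fibre by its strata, tensor with $F_0$, and apply these filtrations. This gives a filtration of $F_0$ whose length $\ell$ is independent of $N$. Each factor is a direct sum of objects $A_{\rho,j}\otimes\chi[s]$, pushed forward from $V_\rho$, with $\chi$ a character of $G$. We call these summands *bricks*.

The *position* of a brick is the point (barycentre of $\rho$, $\chi$) of the torus
$$X_N=\mathbb R^n/P\ \times\ \mathbb R^n/M^T\mathbb Z^n .$$
We identify characters with $\mathbb Z^n$ using the sign for which toric fans are the outer normal fans of ample polytopes.

**Lemma 5.3.** There are $O(N^n)$ bricks, and their shifts are bounded. There is a constant $d_0$ such that equivariant $\operatorname{Ext}^1$ vanishes between bricks whose positions are more than $d_0$ apart.

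*Proof.* Let $A$ be a fixed perfect complex on the special fibre of $\mathcal Y$. Comparing phases and using Serre duality shows that $\operatorname{Hom}^*(A,p_*F_0)$ lies in a fixed range of degrees. By the mass–Hom bound, its total dimension is $O(N^n)$.

Beilinson's resolution on $\mathbb P$ then bounds the cohomological amplitude of $F_0$, and Nakayama's lemma bounds that of $\mathcal E$. Since $\mathcal Y_P$ is regular of dimension $n+1$, the Tor-amplitude of $F_0$ is bounded too.

Summed over a translation class of simplices, the multiplicity spaces of the bricks are $H^*(p_*F_0\otimes K)$. Here $K$ is one of finitely many fixed coherent complexes, namely the pushforwards of the duals of the $A^\sharp_{\rho,j}$. These groups lie in a fixed range of degrees. In that range we may replace $K$ by a fixed long truncation of a locally free resolution. This proves the first two claims.

Bricks on disjoint strata are orthogonal. For intersecting strata, only finitely many Ext groups between the objects $A_{\rho,j}$ occur, up to translation, because the shifts are bounded. Each is a finite-dimensional $T$-representation independent of $N$. After twisting, it has $G$-invariants only if the two characters differ by one of its weights modulo $M^T\mathbb Z^n$. ∎

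**Lemma 5.4.** There is a constant $d_1$ with the following property. For every box $U\subset X_N$ there is a triangle
$$C\to F_0\to F_{\rm in}\oplus F_{\rm out},$$
and the bricks are partitioned among filtrations of $C$, $F_{\rm in}$ and $F_{\rm out}$. The bricks of $C$ lie within $d_1$ of $\partial U$. Those of $F_{\rm in}$ lie in $U$, and those of $F_{\rm out}$ lie outside $U$.

*Proof.* We claim that for any set $\Sigma$ there is a triangle $C\to F_0\to F'$ partitioning the bricks, in which $C$ receives all bricks in $\Sigma$ and only bricks within $\ell d_0$ of $\Sigma$.

Use induction on $\ell$, and write $*$ for extension. Split the last factor of the filtration as $K_1\oplus K_2$, where $K_1$ consists of its bricks in $\Sigma$. Apply the induction hypothesis to the preceding part of the filtration and the $d_0$-neighbourhood of $\Sigma$. This gives
$$F_0\in C''*F''*K_1*K_2.$$
By Lemma 5.3, $\operatorname{Ext}^1(K_1,F'')=0$. So the middle two terms can be exchanged, which proves the claim.

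Now take $\Sigma$ to be the $d_0$-neighbourhood of $\partial U$. There are no extensions between the bricks of $F'$ inside $U$ and those outside. So $F'$ splits as required. ∎

### 5.5 The polyhedral cycle

Let $\mathcal L$ be a $T$-equivariant line bundle on $V_\rho$. Its weights at the fixed points are indexed by the maximal simplices containing $\rho$. They lie in an affine space parallel to the annihilator $\rho^\perp$.

Map the dual cell $\rho^*$ into this affine space as follows. Send the barycentre of each $\rho'\supset\rho$ to the average of the weights at the maximal simplices containing $\rho'$. Extend affinely over the barycentric subdivision. Let $\Pi_\rho(\mathcal L)$ be the resulting integral chain. It has two properties.

- Its boundary is the signed sum of the chains $\Pi_{\rho'}(\mathcal L|_{V_{\rho'}})$, over the simplices $\rho'$ having $\rho$ as a facet.
- Its signed lattice volume is $\int_{V_\rho}\operatorname{ch}\mathcal L$. For ample $\mathcal L$ the chain is the moment polytope, and both sides are polynomial in $\mathcal L$.

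Line bundles generate $K_0^T(V_\rho)$, and $\Pi_\rho$ extends linearly to this group. To check this, use induction on $\dim V_\rho$. The case of a point is clear. In general, a relation among line bundles gives, by the boundary formula and induction, a compactly supported top-dimensional cycle in a union of parallel affine spaces. Such a cycle is zero.

By (14), $\Pi_\rho$ descends to $K_0^G(V_\rho)$, with values in chains on $\mathbb R^n/M^T\mathbb Z^n$. Define
$$S_N=\sum_\rho\rho\times\Pi_\rho(F_0|_{V_\rho}),$$
orienting $(\rho,\rho^*)$ positively in $\mathbb R^n$. The boundary terms cancel as they do in the cycle $\sum\rho\times\rho^*$. So $S_N$ is a closed integral current in $X_N$.

Each cell of $S_N$ is parallel to $\rho\times\rho^\perp$, so $S_N$ is Lagrangian. Each brick contributes a chain of bounded volume within bounded distance of its position. Hence $\operatorname{Vol}(S_N)=O(N^n)$.

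The integral of $\Omega_Q$ over $\rho\times\Pi_\rho(a_\rho)$ is the $\rho$-term on the right of (11). Apply Lemma 5.1 to the restrictions of $p_*F_0$. This gives
$$\int_{S_N}\Omega_Q=\chi(p_*F_0\otimes L_Q^{-1})=\det M\cdot Z_{Q'}(F).$$

Now consider the conformally symplectic isomorphism
$$\lambda:X_N\to X,\qquad \lambda(x,y)=N^{-1}\big(M_0x,\ c^{-1}M_0^{-T}y\big).$$
It satisfies $\lambda^*\Omega_{Q'}=\Omega_Q/\det M$. So $\lambda_*S_N$ has the same periods as $[F]$. Lagrangian classes are primitive, so $\lambda_*S_N$ represents $[F]$. Its volume is bounded independently of $N$.

Pass to a subsequence along which $\lambda_*S_N$ converges to a closed integral Lagrangian current $S$ in the class $[F]$. We may also assume that the measures
$$N^{-n}\sum_{\rm bricks}\delta_{\lambda({\rm position})}$$
converge to a finite measure $\nu$.

### 5.6 The limit has constant phase

Let $U\subset X$ be a box with $\nu(\partial U)=0$, and put $U_N=\lambda^{-1}U$. The number of bricks within any fixed distance of $\partial U_N$ is $o(N^n)$.

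Apply Lemma 5.4 to $U_N$ and push forward by $p$, which we omit from the notation. The object $C$ has mass $o(N^n)$. Since $F_0$ is semistable, the triangle inequality gives
$$|Z^c(F_{\rm in})|+|Z^c(F_{\rm out})|\le|Z^c(F_0)|+o(N^n).$$
Also $Z^c(F_{\rm in})+Z^c(F_{\rm out})=Z^c(F_0)+o(N^n)$, and $Z^c(F_0)$ has phase $\tilde\theta$. Therefore
$$|Z^c(F_{\rm in})|-\operatorname{Re}\big(e^{-i\tilde\theta}Z^c(F_{\rm in})\big)=o(N^n). \tag{15}$$

We now compare $Z^c(F_{\rm in})$ with an integral over $S_N$. Expand each class $[F_0|_{V_\rho}]$ in bricks and keep the terms with position in $U_N$. Forget equivariance and sum over translates of $\rho$. This gives a family $a$ as in §5.2.

The full equivariant classes are compatible under restriction. The restriction of one brick is a bounded combination of brick classes at nearby positions. So only bricks near $\partial U_N$ contribute to $a_\rho|_{V_{\rho'}}-a_{\rho'}$, and these differences are $o(N^n)$.

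The two sides of (11) are linear functions on a fixed finite-dimensional space, and they agree on the compatible families. So on $a$ they differ by $o(N^n)$. Up to further errors $o(N^n)$, the left side is $\chi(F_{\rm in}\otimes L_Q^{-1})$ and the right side is $\int_{S_N\cap U_N}\Omega_Q$. Summing over the $Q_k$ with coefficients $\gamma_k$ gives
$$\frac{Z^c(F_{\rm in})}{\det M}=\int_{\lambda_*S_N\cap U}\tilde\Omega+o(1)\ \longrightarrow\ \int_{S\cap U}\tilde\Omega .$$
The convergence holds because $\nu(\partial U)=0$, and any limit of the volume measures of $\lambda_*S_N$ is bounded by a multiple of $\nu$.

Since $\det M$ is a constant times $N^n$, (15) shows that $e^{-i\tilde\theta}\int_{S\cap U}\tilde\Omega$ is real and nonnegative. This holds for every such box. So $e^{-i\tilde\theta}\tilde\Omega$ restricts to a nonnegative measure on $S$, and
$$\int_S|\tilde\Omega|=|\tilde Z(F)| .$$

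Given $\eta>0$, choose $c$ so large that $|\tilde\Omega-\Omega_\tau|\le\eta$ on unit Lagrangian planes and $|\tilde Z(F)-Z_\tau(F)|\le\eta$. Since $S$ is Lagrangian,
$$(1-\eta)\operatorname{Vol}(S)\le|Z_\tau(F)|+\eta .$$
By §5.1, this proves Theorem B. ∎
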